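\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Zelmanov's theorem on Lie algebras with identity]
{A short proof of Zelmanov's theorem on Lie algebras with identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{the Burnside problem, Lie algebras, PI-algebras, just infinite algebras}
\subjclass[2020]{17B01, 17B30, 16R10, 20F40}

\begin{abstract}
E.~Zelmanov proved that a finitely generated Lie algebra with a polynomial
identity is nilpotent whenever all commutators in its generators are
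ad-nilpotent. We give a short elementary proof, valid over every field. A
dimension count in a just infinite associative algebra takes the place of
Jordan algebras, sandwiches and divided polynomials.
\end{abstract}

\maketitle

\section{Introduction}

A.~G.~Kurosh \cite{Ku} asked whether a finitely generated associative algebra
must be nilpotent if each of its elements is. E.~S.~Golod \cite{G} found a
counterexample. For algebras with a polynomial identity the answer is positive
(J.~Levitzki \cite{Le}, I.~Kaplansky \cite{Ka}), and A.~I.~Shirshov \cite{Sh}
showed that for such algebras only the words in the generators need be assumed
nilpotent. This paper concerns the Lie counterpart of Shirshov's theorem.

Throughout, $F$ is an arbitrary field. A \emph{polynomial identity} of a Lie
$F$-algebra $L$ is a nonzero element of the free Lie algebra that vanishes
under all substitutions from $L$. We call $a\in L$ \emph{ad-nilpotent} if some
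power of the operator $\ad(a)\colon x\mapsto[x,a]$ is zero. A \emph{Lie set} is
a subset closed under the bracket. We write $S\langle a_1,\dots,a_m\rangle$ for
the Lie set formed by $a_1,\dots,a_m$ and all their iterated commutators.

\begin{theorem}[E.~Zelmanov {\cite[Theorem 1.1]{Z3}}]\label{main}
Let $L$ be a Lie algebra over $F$ with generators $a_1,\dots,a_m$. Suppose that
$L$ has a polynomial identity and that all elements of
$S\langle a_1,\dots,a_m\rangle$ are ad-nilpotent. Then $L$ is nilpotent.
\end{theorem}

The main applications are to groups. By classical reductions (see \cite{VL}),
the theorem solves the Restricted Burnside Problem for prime power exponents, a
result of A.~I.~Kostrikin \cite{Ko} for prime exponents and of Zelmanov
\cite{Z1,Z2} in general. It also implies that a finitely generated
residually-$p$ torsion group is finite if its pro-$p$ completion has a
nontrivial identity \cite[Theorem 1.3]{Z3}.

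The proof in \cite{Z3}, which extends the methods of \cite{Z1,Z2}, is the only
earlier proof of the full theorem that we know. It takes about fifty pages. It
develops a calculus of divided polynomials, and it relies on the classification
of strongly prime quadratic Jordan algebras \cite{MZ}, on the
Kostrikin--Zelmanov theorem about sandwiches \cite{KZ}, and on the structure
theory of associative PI-algebras. Characteristic zero is treated separately.
The method has recently been adapted by D.~Peng and J.~Yang \cite{PY} in their
work on periodic profinite groups.

The proof below uses none of these tools. The one fact about identities that we
quote is that they can be made multilinear.

Associative algebras will have a unit and will carry the bracket
$[a,b]=ab-ba$. A subset $T$ of such an algebra is \emph{nilpotent} if, for some
$N\geq1$, all products of $N$ elements of $T$ are zero. We then write $T^N=0$.
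We obtain Theorem~\ref{main} from its associative form.

\begin{theorem}\label{assoc}
Let $b_1,\dots,b_m$ be elements of an associative $F$-algebra $R$. Suppose that
all elements of $S\langle b_1,\dots,b_m\rangle$ are nilpotent, and that some
nonzero multilinear associative polynomial $h(y_1,\dots,y_n)$, $n\geq1$,
vanishes on this Lie set. Then the set $\{b_1,\dots,b_m\}$ is nilpotent.
\end{theorem}

When $h$ is a Lie polynomial, this is a known consequence of Theorem~\ref{main}
(see \cite[Proposition 1]{BP}). Here it is proved directly.

Let us outline the argument. A counterexample can be taken to be a graded just
infinite algebra $A$. Given an $r$-tuple $\ba$ of commutators, consider the
bimodule $A\ba A\subseteq A^{\oplus r}$. Because of the identity, it is
generated as a right module by $k$ elements, where $k$ does not depend on $r$
or $\ba$. If the entries of $\ba$ are independent in a suitable sense, then
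$A\ba A$ has finite codimension in $A^{\oplus r}$. Counting dimensions gives
$r\leq k$. This bound is enough to run the usual proof of Engel's theorem.

Several ingredients are borrowed, although we prove all of them. The passage to
a just infinite algebra (Lemma~\ref{ji}) is standard and is made in
\cite[\S3]{Z3}. Lemma~\ref{upper}, including its use of a weak identity of least
degree, is a reformulation of \cite[Lemma 6.1]{Z3}. Definition~\ref{dep} comes
from W.~S.~Martindale's theory \cite{Ma}: in a prime ring it amounts to linear
dependence over the extended centroid (see \cite[\S2.3]{BMM}).
Lemma~\ref{engel} is N.~Jacobson's argument for weakly closed sets
\cite[Chapter II]{J}. The new step is the dimension count in
Proposition~\ref{rank}.

\section{Just infinite algebras}\label{S2}

A graded algebra is \emph{graded just infinite} if its dimension is infinite
while all its nonzero graded two-sided ideals have finite codimension. Let
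$F\langle X\rangle$ be the free associative algebra on a finite set $X$, graded
by the length of words.

\begin{lemma}\label{ji}
Every graded ideal $J$ of infinite codimension in $F\langle X\rangle$ lies in a
graded ideal $P$ such that $F\langle X\rangle/P$ is graded just infinite.
\end{lemma}

\begin{proof}
A graded ideal has finite codimension exactly when it contains all words of
some length $N$. There are finitely many words of length $N$, so if the union
of a chain of ideals contains them all, then so does a member of the chain.
Zorn's lemma therefore gives an ideal $P\supseteq J$ that is maximal among the
graded ideals of infinite codimension.
\end{proof}

Now let $A=\bigoplus_{t\geq0}A_t$ be a graded associative algebra with $A_0=F$,
generated by elements $x_1,\dots,x_m\in A_1$. Put
\[
A_+=\bigoplus_{t\geq1}A_t,\qquad g(t)=\dim(A_0+\dots+A_t),\qquad
S=S\langle x_1,\dots,x_m\rangle .
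\]
The elements of $S$ are homogeneous and lie in $A_+$. Their linear span $V$ is
a Lie subalgebra of $A$. An associative polynomial that vanishes on $V$ is
called a \emph{weak identity}. A multilinear polynomial is a weak identity as
soon as it vanishes on $S$. For the rest of this section we assume that
\begin{itemize}
\item[(A1)] $A$ is graded just infinite;
\item[(A2)] there is a nonzero multilinear weak identity.
\end{itemize}
By (A1), $g(t)\to\infty$, and each nonzero graded ideal of $A$ contains $A_t$
for all large $t$.

We regard the direct sum $A^{\oplus r}$ as an $A$-bimodule, with $A$ acting on
each coordinate. Let $a_1,\dots,a_r$ be nonzero elements of $S$, of degrees
$e_1,\dots,e_r$, and let $\ba=(a_1,\dots,a_r)$. For $t\geq0$ let $B_t(\ba)$ be
the span of the vectors
\[
u\ba v=(ua_1v,\dots,ua_rv),\qquad u\in A_i,\quad v\in A_j,\quad i+j=t .
\]
Then
\begin{equation}\label{incl}
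B_t(\ba)\subseteq A_{t+e_1}\oplus\dots\oplus A_{t+e_r}.
\end{equation}
Hence the sum of the spaces $B_t(\ba)$ is direct, and they form a grading of
the subbimodule generated by $\ba$. We shall estimate their dimensions from
above and from below.

\begin{lemma}\label{upper}
There is an integer $k$, independent of $r$ and $\ba$, such that
\[
\sum_{j=0}^{t}\dim B_j(\ba)\leq k\,g(t)\qquad\text{for all }t\geq0 .
\]
\end{lemma}

\begin{proof}
Take a nonzero multilinear weak identity $h(y_1,\dots,y_n)$ of least degree.
Since $V\neq0$, we have $n\geq2$. Collecting monomials by their last letter,
write
\[
h=\sum_{i=1}^{n}h_i(y_1,\dots,\widehat{y_i},\dots,y_n)\,y_i .
\]
After renumbering the variables we may assume that $h_n\neq0$. By minimality
$h_n$ is not a weak identity, so
\[
c=h_n(s_1,\dots,s_{n-1})\neq0
\]
for some $s_1,\dots,s_{n-1}\in S$. The element $c$ is homogeneous. By (A1)
there is $d\geq1$ such that the ideal $AcA$ contains $A_t$ for all $t\geq d$.
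Put $k=g(d-1)$. None of these choices involves $\ba$.

Write $B_t=B_t(\ba)$, $B=\bigoplus_tB_t$ and $W=B\cap V^{\oplus r}$. Note that
$BA_+$ is a subbimodule of $B$. If $\bw\in W$, then $x_i\bw-\bw x_i\in W$,
because $V$ is a Lie algebra containing $x_i$. Thus both $\bw x_i$ and
\[
x_i\bw=(x_i\bw-\bw x_i)+\bw x_i
\]
lie in $W+BA_+$. So $W+BA_+$ is a subbimodule of $B$. It contains $\ba$, whence
\begin{equation}\label{BW}
B=W+BA_+ .
\end{equation}

Let $\bw\in W$. Every coordinate $w$ of $\bw$ lies in $V$ and therefore
satisfies $h(s_1,\dots,s_{n-1},w)=0$. Together these $r$ equations say that
\[
c\,\bw=-\sum_{i=1}^{n-1}
h_i(s_1,\dots,\widehat{s_i},\dots,s_{n-1},\bw)\,s_i .
\]
The right-hand side is a linear combination of vectors $u\bw vs_i$ with
$u,v\in A$, so it lies in $BA_+$. By \eqref{BW} we get $cB\subseteq BA_+$.
Consequently
\[
A_t\ba\subseteq AcA\,\ba\subseteq AcB\subseteq BA_+
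\qquad\text{for } t\geq d .
\]

Since $A$ is generated by $A_1$, the component of $BA_+$ of degree $t\geq1$ is
$B_{t-1}A_1$, and $B_t=A_t\ba+B_{t-1}A_1$. We have just seen that the summand
$A_t\ba$ can be dropped when $t\geq d$. Induction on $t$ gives
\[
B_t=\sum_{i=0}^{\min(t,\,d-1)}A_i\,\ba\,A_{t-i}.
\]
Hence $B_0+\dots+B_t$ is contained in
$(A_0+\dots+A_{d-1})\,\ba\,(A_0+\dots+A_t)$, a space of dimension at most
$k\,g(t)$.
\end{proof}

Let $\cM\subseteq\End_F(A)$ be the span of the operators $z\mapsto uzv$, where
$u,v\in A$.

\begin{definition}\label{dep}
An element $a\in A$ \emph{depends} on a subset $T\subseteq A$ if every operator
from $\cM$ that vanishes on $T$ also vanishes at $a$. A sequence
$a_1,\dots,a_r$ is \emph{independent} if no $a_i$ depends on
$\{a_1,\dots,a_{i-1}\}$.
\end{definition}

The terms of an independent sequence are nonzero, since $0$ depends on every
set.

\begin{lemma}\label{lower}
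If $a_1,\dots,a_r\in S$ is an independent sequence, then \eqref{incl} is an
equality for all large $t$.
\end{lemma}

\begin{proof}
Let $\cM_t$ be the span of the operators $z\mapsto uzv$ with $u\in A_i$,
$v\in A_j$, $i+j=t$. Then $\cM=\sum_t\cM_t$ and
\[
B_t(\ba)=\{(\varphi(a_1),\dots,\varphi(a_r)):\varphi\in\cM_t\}.
\]
For $1\leq i\leq r$ put
\[
I_i=\{\varphi(a_i):\varphi\in\cM,\
\varphi(a_1)=\dots=\varphi(a_{i-1})=0\}.
\]
This is an ideal of $A$, because $\varphi$ may be replaced by
$z\mapsto u\varphi(z)v$. It is nonzero by independence. Write an operator
$\varphi$ from this definition as $\sum_t\varphi_t$ with $\varphi_t\in\cM_t$.
Since $\varphi_t(a_j)\in A_{t+e_j}$, each $\varphi_t$ again vanishes at
$a_1,\dots,a_{i-1}$. It follows that $I_i$ is graded, and that for every
$z\in I_i\cap A_{t+e_i}$ the space $B_t(\ba)$ contains a vector
\[
(0,\dots,0,z,*,\dots,*)
\]
with $z$ in position $i$. By (A1), for large $t$ we have
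$A_{t+e_i}\subseteq I_i$ for all $i$. These triangular vectors then span
$A_{t+e_1}\oplus\dots\oplus A_{t+e_r}$.
\end{proof}

\begin{proposition}\label{rank}
An independent sequence in $S$ has at most $k$ terms. Consequently, every set
$T\subseteq S$ has a finite subset on which all elements of $T$ depend.
\end{proposition}

\begin{proof}
Let $a_1,\dots,a_r\in S$ be independent. By Lemmas~\ref{upper} and~\ref{lower}
there is a constant $C$ such that, for all $t$,
\[
k\,g(t)\ \geq\ \sum_{j=0}^{t}\dim B_j(\ba)
\ \geq\ \sum_{i=1}^{r}g(t+e_i)-C\ \geq\ r\,g(t)-C .
\]
Since $g(t)\to\infty$, we conclude that $r\leq k$. For the second assertion,
take the terms of a longest independent sequence in $T$ (possibly empty).
\end{proof}

\section{Nilpotent Lie sets}

\begin{lemma}\label{local}
Let $A$ and $S$ be as in Section~\ref{S2}, and assume {\rm(A1)} and {\rm(A2)}.
If all finite subsets of a set $T\subseteq S$ are nilpotent, then $T$ is
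nilpotent.
\end{lemma}

\begin{proof}
By Proposition~\ref{rank}, all elements of $T$ depend on a finite set
$T_0\subseteq T$. Let $T_0^N=0$. We show by induction on $j=0,1,\dots,N$ that
\[
t_1\cdots t_N=0\quad\text{whenever }t_1,\dots,t_j\in T
\text{ and }t_{j+1},\dots,t_N\in T_0 .
\]
For $j=0$ this is the choice of $N$. For $j\geq1$ the operator
\[
z\mapsto t_1\cdots t_{j-1}\,z\,t_{j+1}\cdots t_N
\]
belongs to $\cM$ and vanishes on $T_0$ by the induction hypothesis. Hence it
vanishes at $t_j$. The case $j=N$ says that $T^N=0$.
\end{proof}

\begin{lemma}\label{engel}
Let $S$ be a Lie set of nilpotent elements in an associative algebra, and let
$T\subsetneq S$ be a nilpotent Lie set containing $0$. Then $T\cup\{s\}$ is a
nilpotent Lie set for some $s\in S\setminus T$.
\end{lemma}

\begin{proof}
Let $T^N=0$, and start with any $s\in S\setminus T$. If $[s,t]$ or $[t,s]$ lies
outside $T$ for some $t\in T$, replace $s$ by that commutator, and repeat.
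After $2N-1$ replacements we would have a linear combination of products
$us_0v$, where $s_0$ is the starting element and $u,v$ are words in $T$ of
total length $2N-1$. All such products are zero, and $0\in T$. So the process
stops earlier, at an element $s\in S\setminus T$ with $[s,t],[t,s]\in T$ for
all $t\in T$. In particular $T\cup\{s\}$ is a Lie set.

Let $s^q=0$, and consider a product of $Nq$ elements of $T\cup\{s\}$. If fewer
than $N$ factors come from $T$, then more than $N(q-1)$ factors equal $s$, and
they form at most $N$ consecutive blocks. One block has length at least $q$, so
the product is zero. Otherwise, move the factors $s$ to the right by the rule
$st=ts+[s,t]$. Both terms keep the number of factors from $T$. The product thus
becomes a sum of terms $t_1\cdots t_js^l$ with $t_i\in T$ and $j\geq N$, and
again it is zero.
\end{proof}

\section{Proof of Theorem \ref{main}}

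\begin{proof}[Proof of Theorem~\ref{assoc}]
Let $X=\{x_1,\dots,x_m\}$, and let $\pi\colon F\langle X\rangle\to R$ be the
homomorphism with $\pi(x_i)=b_i$. The homogeneous elements of $\ker\pi$ span a
graded ideal $J$. If $J$ has finite codimension, then it contains all words of
some length, which is the assertion of the theorem.

Suppose that $J$ has infinite codimension. By Lemma~\ref{ji} there is a graded
just infinite algebra $A=F\langle X\rangle/P$ with $P\supseteq J$. Let
$S\subseteq A$ be the Lie set generated by the images of $x_1,\dots,x_m$. Each
commutator $\rho\in S\langle x_1,\dots,x_m\rangle\subseteq F\langle X\rangle$
is homogeneous. So are its powers, and so are the values
$h(\rho_1,\dots,\rho_n)$ on such commutators. By hypothesis, $J$ therefore
contains a power of each $\rho$ and all these values of $h$. Thus $A$ satisfies
(A1) and (A2), and all elements of $S$ are nilpotent.

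Consider the nilpotent Lie sets $T$ with $0\in T\subseteq S$. One of them is
$\{0\}$. The union of a nonempty chain of such sets is a Lie set whose finite
subsets are nilpotent, so it is nilpotent by Lemma~\ref{local}. By Zorn's lemma
there is a maximal such set, and by Lemma~\ref{engel} it equals $S$. Since $S$
contains the generators of $A$, we get $A_t=0$ for all large $t$. This
contradicts $\dim A=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $L\neq0$. Over any field, a Lie algebra with a polynomial
identity has a nonzero multilinear one (see \cite{B}). By anticommutativity and
the Jacobi identity, this can be written in terms of left-normed commutators as
\[
\sum_{\sigma}\alpha_\sigma\,[y_0,y_{\sigma(1)},\dots,y_{\sigma(n)}]=0 ,
\]
where $n\geq1$, $\sigma$ runs over the permutations of $\{1,\dots,n\}$, and
some $\alpha_\sigma\in F$ is nonzero. Let $R=\End_F(L)$, with operators acting
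on the right, so that $\ad([a,b])=[\ad(a),\ad(b)]$. The identity says that the
nonzero multilinear polynomial
\[
h=\sum_{\sigma}\alpha_\sigma\,y_{\sigma(1)}\cdots y_{\sigma(n)}
\]
vanishes on $\ad(L)$. The Lie set generated by $\ad(a_1),\dots,\ad(a_m)$ is the
image of $S\langle a_1,\dots,a_m\rangle$ under $\ad$, so it consists of
nilpotent operators. Theorem~\ref{assoc} gives an $N$ such that
\[
\ad(a_{i_1})\cdots\ad(a_{i_N})=0\qquad\text{for all }i_1,\dots,i_N .
\]
Hence all left-normed commutators of length greater than $N$ in
$a_1,\dots,a_m$ are zero. They span the term $L^{N+1}$ of the lower central
series, and so $L$ is nilpotent.
\end{proof}

\end{document}
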